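\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hr}{H_{\mathrm{res}}}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varphi}

\begin{document}

\title{Central extensions of the Nottingham group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ershov proved that the Nottingham group over a prime field of odd
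characteristic is finitely presented as a pro-$p$ group. We prove that
it is finitely presented over every finite field of characteristic two.
For $\F_2$ this solves Problem 14.55(b) of the Kourovka Notebook. We
also show that over $\F_p$ with $p\ge 11$ the minimal number of relations
is five. Both results come from a study of central extensions by their
level. The main tool is invariance under the action of the group on
vector fields and densities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about the central extensions of the Nottingham group. We
show that in characteristic two there are only finitely many, and we
count them over the prime fields $\F_p$ with $p\ge 11$.

The Nottingham group $N=N(k)$ of a finite field $k$ of characteristic $p$
consists of the substitutions $t\mapsto t+a_1t^2+a_2t^3+\cdots$ with
$a_i\in k$. Such groups go back to Jennings \cite{Jen}; a survey is
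\cite{Cam2}. The group $N$ is a finitely generated pro-$p$ group. By a
theorem of Camina \cite{Cam1}, $N(\F_p)$ contains every countably based
pro-$p$ group as a closed subgroup.

The minimal number of relations of a finitely generated pro-$p$ group
$G$ is $\dim H^2(G,\F_p)$, see \cite[I.4.3]{Se}. Finite presentability
is therefore a question about central extensions. Leedham-Green posed it
for $N(\F_p)$ in \cite[Problem 14.55]{Kou}, in part (a) for odd $p$ and
in part (b) for $p=2$.

Ershov \cite{Er} solved part (a) and bounded the number of relations by
$p+2$. He starts from the graded Lie algebra of $N$. For $p\ge5$ this is
the positive part of a twisted loop algebra of the simple modular Witt
algebra. It has infinitely many central extensions of Virasoro type, see
also \cite{Car}, and one has to show that almost all of them do not come
from the group. For $p=2$ the graded Lie algebra is metabelian and not
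finitely generated, so the situation is quite different. To our knowledge
part (b) has remained open, and the exact number of relations has not been
determined for odd $p$.

Our method is taken from the classification of local cocycles of Lax
operator algebras by Schlichenmaier and Sheinman \cite{SS}, which builds
on \cite{Sch}. There the level of a pair of homogeneous elements is the
sum of their degrees, and the cocycles vanish above some level. Invariance
under vector fields gives recursions for the values at the highest level,
and a descending induction fixes the cocycle. A continuous cocycle of $N$
is automatically bounded from above, and conjugation supplies the
invariance. Central extensions of filtered groups have been studied by
their depth before, in \cite{PR} and \cite{Er}. From \cite{Er} we also
take the principle that one must retain the action of the group and the
$p$-th power map, and not only the graded Lie algebra.

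The article is organized as follows. In Section~\ref{S:groups} we
introduce the filtration of $N$ and the modules of densities. In
characteristic two every derivative is a square. Hence $N$ acts on
half-densities, and on them it acts approximately by multiplication
operators. This makes up for the lack of a simple Lie algebra.

In Section~\ref{S:cocycles} we define the level of a central extension and
describe the extension by a crossed homomorphism, a commutator form and a
squaring function. Our main result is Theorem~\ref{T:main}. It says that
$N(k)$ is finitely presented if $k$ has characteristic two, and that
$\dim H^2(N(\F_p),\F_p)=5$ for $p\ge 11$. The value five is, as far as we
recall, the one expected in \cite{Er}.

The first statement is proved in Sections~\ref{S:crossed}
and~\ref{S:two}. A sequence of extensions of growing level has a limit,
which is a crossed homomorphism with values in quadratic differentials.
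Invariance leaves one candidate, the analogue of the Virasoro cocycle, and
the squaring function excludes it. The second statement is proved in
Section~\ref{S:odd}, with the Lie algebra calculations collected in
Appendix~\ref{S:app}.

The proof in characteristic two uses compactness and gives no explicit
number of relations. We do not determine that number for $p\le 7$.

\section{The groups and their filtration}\label{S:groups}

\subsection{The groups}
Let $R=k[[t]]$ and $K=k((t))$, and let $\ord$ be the valuation of $K$. By
$O(f)$ we denote an element of $fR$. We regard $N$ as the group of
continuous $k$-automorphisms $g$ of $K$ with $g(t)=t+O(t^2)$, and we set
\[
F_g=g(t)-t,\qquad g'=\frac{d\,g(t)}{dt},\qquad |g|=\ord F_g-1 .
\]
The number $|g|$ is the \emph{depth} of $g$. The elements of depth $\ge m$
form an open normal subgroup $N_m$. We write $[g,h]=g^{-1}h^{-1}gh$.

We identify the vector field $F\,d/dt$ with $F\in K$. The vector fields
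form an $N$-module $\Theta$ with $\ga*F=\ga(F)/\ga'$. Put
$\Theta_m=t^{m+1}R$ and $e_m=t^{m+1}$. If $g\in N_m$, then $g-1$ is the sum
of $F_g\,d/dt$ and an operator raising orders by at least $2m$. Hence
$g\mapsto F_g$ induces an isomorphism of $N$-modules
\begin{equation}\label{E:layer}
N_m/N_{2m}\cong\Theta_m/\Theta_{2m}.
\end{equation}
For the same reason, if $g\in N_i$ and $h\in N_j$, then
\begin{align}
F_{[g,h]}&\equiv F_gF_h'-F_g'F_h \mod \Theta_{i+j+\min(i,j)},\label{E:comm}\\
F_{g^2}&\equiv F_gF_g' \mod \Theta_{3i}\qquad\text{if } p=2.\label{E:square}
\end{align}

\subsection{Densities in characteristic two}
From here to the end of Section~\ref{S:two} we assume $p=2$, except in the
statement of Theorem~\ref{T:main}(b).

Every $F\in K$ has a unique expression $F=F_0^2+tF_1^2$. We put
$F^\flat=F_1=\sqrt{F'}$. The map $F\,dt\mapsto F^\flat dt$ is the Cartier
operator, and its kernel is the field $K^2$ of squares. With
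$\langle F\rangle=\Tr_{k/\F_2}\res(F\,dt)$ and $j(\ga)=\sqrt{\ga'}$ we have
\begin{equation}\label{E:flat}
(f^2F)^\flat=fF^\flat,\qquad \ga(F)^\flat=\ga(F^\flat)\,j(\ga),\qquad
\langle F\rangle=\langle F^\flat\rangle .
\end{equation}

\begin{definition}
For $\al\in\Z_2$ and $r\in\Z$, the module of densities $D(\al,r)$ is $K$
with the action
\[
\ga*F=\ga(F)\,\bigl(\ga(t)/t\bigr)^{\al}\,j(\ga)^r .
\]
\end{definition}

Its elements stand for $F\,t^\al(dt)^{r/2}$, and $\Theta=D(0,-2)$. The
pairing $\langle FG\rangle$ is invariant and identifies $D(-\al,2-r)$ with
the continuous dual of $D(\al,r)$. If $\al$ and $r$ are even, then by
\eqref{E:flat} there is an exact sequence of modules
\begin{equation}\label{E:seq}
0\to D(\tfrac\al2,\tfrac r2)\xrightarrow{\ f\mapsto f^2\ }D(\al,r)
\xrightarrow{\ \flat\ }D(\tfrac\al2,\tfrac r2+1)\to0 .
\end{equation}

Let $g\in N_m$ and $F=F_g$. Then $j(g)=1+F^\flat$, and Taylor expansion in
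$D(\al,r)$ gives
\begin{align}
(g-1)*G&=O(t^mG) &&\text{for $r$ even},\label{E:even}\\
(g-1)*G&=(FG)'+O(t^{2m}G) &&\text{for $\al$ even, $r\equiv2\bmod4$},\label{E:lie}\\
(g-1)*G&=F^\flat G+O(t^mG) &&\text{for $r$ odd}.\label{E:odd}
\end{align}

We fix the elements $x:t\mapsto t+t^2$ and $y:t\mapsto t+t^3$. For even $r$
the operator $y-1$ raises orders by at least $2$. For odd $r$ it raises
them by exactly $1$ and is bijective. By \eqref{E:seq} we obtain the
following fact, which will be used repeatedly.

\begin{lemma}\label{L:y}
Let $\al$ be even and $r\equiv2\bmod4$. Then $y-1$ is bijective on the
submodule $K^2\subset D(\al,r)$ and raises orders there by exactly $2$.
This applies in particular to $K^2\subset\Theta$.
\end{lemma}

\begin{lemma}\label{L:inv}
The module $D(\al,r)$ has no non-zero invariants unless $r=0$ and
$\al\in\Z$. The invariants of $D(0,0)$ are the constants.
\end{lemma}
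\begin{proof}
Let $u\ne0$ be invariant. After changing $\al$ by an integer we may assume
$\ord u=0$. Since $y-1$ is injective for odd $r$, the number $r$ is even.
For $g:t\mapsto t+t^n$ with $n$ even we have
$(g-1)*u=t^n(u'+\al u/t)+O(t^{2n-2})$. Hence $u'+\al u/t=0$, so $\al$ is
even and $u'=0$. Now $\sqrt u$ is an invariant of $D(\al/2,r/2)$.
Repeating the argument gives $\al=r=0$ and $u\in k$.
\end{proof}

\begin{proposition}\label{P:fg}
The pro-$2$ group $N$ is finitely generated.
\end{proposition}
\begin{proof}
In $D(0,0)$ a monomial $\xi t^l$ is the leading term of
$(x-1)(\xi t^{l-1})$ if $l$ is even, and of $(y-1)(\xi t^{l-2})$ if $l$ is
odd. By \eqref{E:seq}, each element of $\Theta_{m+5}$ is therefore
congruent to a square in $\Theta_{m+2}$ modulo
$(x-1)*\Theta_{m+1}+(y-1)*\Theta_{m+1}$. That square lies in
$(y-1)*\Theta_m$ by Lemma~\ref{L:y}. From \eqref{E:layer} we get
$N_{m+5}\subset[N,N]N_{m+6}$ for $m\ge6$. So the closure of $[N,N]$
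contains $N_{11}$.
\end{proof}

\section{Cocycles}\label{S:cocycles}

\subsection{The level of a central extension}
Let $E$ be a profinite central extension of $N$ by a group
$\langle z\rangle$ of order two. We write $\hat g$ for a lift of $g\in N$.
The elements $[\hat g,\hat h]$ and $\hat g^2$ do not depend on the lifts.

\begin{definition}\label{D:level}
The \emph{level} of $E$ is the least $w\ge0$ for which there is a
continuous homomorphic section $s:N_{w+1}\to E$ with
\[
[\hat g,\hat h]=s([g,h])\ \text{ if } |g|+|h|>w,\qquad
\hat g^2=s(g^2)\ \text{ if } 2|g|>w .
\]
\end{definition}

The level is finite. Indeed, for some $n$ there is a section $s$ over $N_n$
whose image is an open normal subgroup of $E$, and the conditions hold for
$w=2n$. If the level is at most $w$, then $E$ is the pullback of an
extension of the finite group $N/N_{w+1}$.

\subsection{The three components of an extension}
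Let $E$ have level $w>0$, and put $m=\lceil 3w/4\rceil$. The preimage of
$N_m$ in $E$ is elementary abelian modulo $s(N_{w+1})$. So $s$ extends to a
homomorphic section over $N_m$. Any continuous homomorphic section over
$N_m$ defines three functions with values in $\F_2$:
\begin{align*}
\hat g^{-1}s(h)\hat g&=s(g^{-1}hg)\,z^{\vp(g)(h)} &&(h\in N_m),\\
[\hat g,\hat h]&=s([g,h])\,z^{b(g,h)} &&(|g|+|h|\ge m),\\
\hat g^2&=s(g^2)\,z^{P(g)} &&(2|g|\ge m).
\end{align*}
The map $\vp$ is a crossed homomorphism from $N$ to the characters of
$N_m$. This means $\vp(g_1g_2)=\vp(g_1)+g_1\vp(g_2)$, where
$(g\lambda)(h)=\lambda(g^{-1}hg)$. The function $b$ is symmetric, and
$b(g,h)=\vp(g)(h)$ for $h\in N_m$. If we multiply $s$ by $z^\lambda$ for a
character $\lambda$, then $\vp$ changes by the coboundary
$\delta\lambda:g\mapsto g\lambda-\lambda$.

We call $s$ \emph{$c$-bounded} if $b(g,h)=0$ for $|g|+|h|>w+c$ and $P(g)=0$
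for $2|g|>w+c$. The section constructed above is $0$-bounded. By
\eqref{E:layer}, if $s$ is $c$-bounded and $w$ is large, each $\vp(g)$ is an
additive function on $\Theta_m$. We also write $b(F_g,F_h)$ and $P(F_g)$ for
$b(g,h)$ and $P(g)$.

\begin{proposition}\label{P:comp}
Let $s$ be $c$-bounded, let $L\ge0$, and let $w$ be large compared with $L$
and $c$. Let $\ga\in N$.

\noindent
(a) If $i,j>L+c$ and $i+j\ge w-L$, then $b$ is bi-additive on
$\Theta_i\times\Theta_j$, and
\[
b(\ga^{-1}*F,\ga^{-1}*G)=b(F,G)+\vp(\ga)\bigl((FG)'\bigr).
\]
(b) If $2i\ge w-L$, then for $F,G\in\Theta_i$
\[
P(F+G)=P(F)+P(G)+b(F,G),\qquad P(\ga^{-1}*F)=P(F)+\vp(\ga)(FF').
\]
\end{proposition}
\begin{proof}
If $g\in N_{L+c+1}$, then $\vp(g)$ vanishes on $N_{w-L}$. The identity
$[g_1g_2,h]=g_2^{-1}[g_1,h]g_2\,[g_2,h]$ in $E$ thus shows that $b$ is a
homomorphism in each argument on $N_i\times N_j$. It vanishes if
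$g\in N_{2i}$ or $h\in N_{2j}$, so \eqref{E:layer} gives bi-additivity.

In (b) the preimage of $N_i$ has central squares and commutators modulo
$s(N_{w+c+1})$. Hence $P(gh)=P(g)+P(h)+b(g,h)$, and $P$ factors through
$N_i/N_{2i}$. The remaining formulas follow by conjugating the definitions
of $b$ and $P$ with $\hat\ga$ and using \eqref{E:comm} and
\eqref{E:square}.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{T:main}
(a) Let $k$ be a finite field of characteristic two. Then $H^2(N(k),\F_2)$
is finite, and $N(k)$ is finitely presented as a pro-$2$ group.

\noindent
(b) Let $p\ge11$. Then $\dim H^2(N(\F_p),\F_p)=5$. Thus a minimal pro-$p$
presentation of $N(\F_p)$ has two generators and five relations.
\end{theorem}
\begin{proof}
By Theorem~\ref{T:bound} below, the levels of all central extensions in (a)
are bounded by one number $w$. So $H^2(N,\F_2)$ is a quotient of the finite
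group $H^2(N/N_{w+1},\F_2)$. Together with Proposition~\ref{P:fg} this gives
(a). Part (b) follows from Propositions~\ref{P:upper} and~\ref{P:lower}.
\end{proof}

Combining (a) with \cite{Er} and \cite{Cam1} we obtain the following.

\begin{corollary}
The group $N(\F_p)$ is finitely presented for every prime $p$. In
particular, for every $p$ there is a finitely presented pro-$p$ group which
contains all countably based pro-$p$ groups as closed subgroups.
\end{corollary}

\section{Crossed homomorphisms with values in densities}\label{S:crossed}

\subsection{Passing to deep elements}
For a map $\psi:N\to K$ put $d_\psi(m)=\inf\{\ord\psi(g)\mid g\in N_m\}$. We
say that $\psi$ has \emph{slope} $\sigma$ if $d_\psi(m)\ge\sigma m-C$ for
some constant $C$ and all $m\ge1$. By \eqref{E:even}, a coboundary
$\delta G$ in $D(\al,r)$ has slope $1$ if $r$ is even.

We fix a non-principal ultrafilter on the natural numbers. Limits and the
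words ``almost all'' refer to it. A sequence in $K$ whose orders are bounded
from below has a limit, since $R$ is compact.

Let $\psi:N\to D(\al,r)$ be a crossed homomorphism of slope
$\sigma\in\{\frac12,1\}$, with $r$ even. For $F\in\Theta$ and large $n$ put
$T=t^{2^n}$, and let $g_F$ be the element $t\mapsto t+TF$. We have
$\ga(T)=T+O(T^2)$ for all $\ga\in N$, and
\[
\psi(\ga g\ga^{-1})=\ga*\psi(g)+(\ga g\ga^{-1}-1)*\psi(\ga).
\]
With \eqref{E:layer} and \eqref{E:even} this yields
\begin{align}
\psi(g_{F+G})&=\psi(g_F)+\psi(g_G)+O(T^{2\sigma}t^{-c}),\label{E:add}\\
\psi(g_{\ga*F})&=\ga*\psi(g_F)+(g_{\ga*F}-1)*\psi(\ga)+O(T^{2\sigma}t^{-c}).
\label{E:eq}
\end{align}
Here $c$ depends only on $C$ and on a lower bound for the orders of $F$ and
$G$. Hence
\[
\chi(F)=\lim_n\,T^{-\sigma}\psi(g_F)
\]
is an additive map $\Theta\to D(\al,r)$ with
$\ord\chi(F)\ge\sigma(\ord F-1)-C$. Below, $c$ stands for various constants
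which do not depend on the parameters that tend to infinity.

\subsection{Slope one}

\begin{proposition}\label{P:vanish}
Let $\al$ be even, $r\equiv2\bmod4$ and $r\ne-2$. Let
$\psi:N\to D(\al,r)$ be a crossed homomorphism such that $\psi$ and
$\psi^\flat$ both have slope $1$. Then $\psi$ is a coboundary.
\end{proposition}
\begin{proof}
Since $r/2+1$ is even, subtracting a coboundary preserves the hypotheses.
Form $\chi$ with $\sigma=1$. By \eqref{E:eq} and \eqref{E:lie},
\begin{equation}\label{E:chi}
\chi(\ga*F)=\ga*\chi(F)+\bigl((\ga*F)\,\psi(\ga)\bigr)'.
\end{equation}
We have $\psi(g_F)'=(\psi(g_F)^\flat)^2=O(T^2t^{-c})$, so the values of
$\chi$ are squares. Put $\chi_0(f)=\sqrt{\chi(f^2)}$. This is an additive
map $D(0,-1)\to D(\al/2,r/2)$ with $\ord\chi_0(f)\ge\ord f-c$, and
\begin{equation}\label{E:chi0}
\chi_0(\ga*f)=\ga*\chi_0(f)+(\ga*f)\,\psi(\ga)^\flat .
\end{equation}

Take $\ga:t\mapsto t+\xi^2t^{2l+1}$ with $\xi\in k$. By \eqref{E:odd} it
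acts on both modules as multiplication by $1+\xi t^l$, up to an operator
raising orders by $2l$. Also $\psi(\ga)^\flat=O(t^{2l-C})$. Hence
\[
\chi_0(\xi t^lf)=\xi t^l\chi_0(f)+O(t^{2l-c}f).
\]
We apply this in two ways to $\xi t^{l+1}f=t^l\cdot\xi tf$, divide by $t^l$
and let $l\to\infty$. The result is $\chi_0(\xi tf)=\xi t\chi_0(f)$. So
$\chi_0$ is $K$-linear, say $\chi_0(f)=hf$. Now \eqref{E:chi0} says that
$\psi^\flat=\delta h$ in $D(\al/2,r/2+1)$.

Subtracting $\delta(th^2)$ we achieve $\psi^\flat=0$. By Lemma~\ref{L:y} we
can then subtract the coboundary of a square and achieve $\psi(y)=0$ as
well. Form $\chi$ and $h$ for this new $\psi$. Then $h$ is invariant, and
$h=0$ by Lemma~\ref{L:inv}, because $r/2+1\ne0$. So $\chi$ vanishes on
$K^2$. It follows that $\ord\chi(F)\ge2\ord F^\flat-c$.

By \eqref{E:chi}, $\chi$ commutes with $y$. The operator $(y-1)^l$ raises
the order of $F^\flat$ by at least $2l$. It raises the order of the square
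$\chi(F)$ by exactly $2l$. Therefore
\[
2l+\ord\chi(F)\ge 4l+2\ord F^\flat-c\qquad\text{for all } l,
\]
and $\chi=0$. Now \eqref{E:chi} gives $(F\psi(\ga))'=0$ for all $F$, whence
$\psi=0$.
\end{proof}

\subsection{Slope one half}
The formula $A(g)=j(g)'/j(g)$ defines a crossed homomorphism $N\to D(0,2)$.
It satisfies
\begin{equation}\label{E:A}
A^\flat=A,\qquad A(g)=(F_g^\flat)'+O(t^{|g|-1}).
\end{equation}
In particular it has slope $\frac12$. We call a crossed homomorphism $\psi$
of slope $\frac12$ \emph{degenerate} if $d_\psi(m)-m/2$ is not bounded from
above.

\begin{proposition}\label{P:half}
Let $\al$ be even, and assume $\al=0$ or $\al\notin\Z$. Let
$\psi:N\to D(\al,2)$ be a crossed homomorphism of slope $\frac12$. Then
there is $a\in k$, with $a=0$ if $\al\ne0$, such that $\psi+aA$ is
degenerate.
\end{proposition}
\begin{proof}
Form $\chi$ with $\sigma=\frac12$. By \eqref{E:eq} and \eqref{E:even} it
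commutes with $N$. If $F$ is a square, Lemma~\ref{L:y} gives
$F=(y-1)^l*F_l$ with $\ord F_l=\ord F-2l$. Then
$\ord\chi(F)\ge2l+(\ord F-2l)/2-c$ for all $l$, so $\chi(F)=0$. Hence
$\chi(F)=\bar\chi(F^\flat)$ for an additive equivariant map
$\bar\chi:D(0,0)\to D(\al,2)$ with $\ord\bar\chi(f)\ge\ord f-c$.

Fix $f$, and let $\ga:t\mapsto t+F$ with $F\in t^lR$ and $l$ large. By
\eqref{E:lie},
\begin{equation}\label{E:bar}
\bar\chi(\ga(f)-f)=(F\bar\chi(f))'+O(t^{2l-c}).
\end{equation}
If $f$ is a square, the left side is $O(t^{2l-c})$. Taking $F=t^l$ and
$F=t^{l+1}$ and letting $l\to\infty$ shows $\bar\chi(f)=0$. For $f=t$ and
$h=\bar\chi(t)$, equation \eqref{E:bar} reads
$\bar\chi(F)=(Fh)'+O(t^{2l-c})$. The choice $F=t^l$ with $l$ even now gives
$h'=0$. Thus
\[
\bar\chi(F)=hF'+O(t^{2l-c})\qquad\text{for } F\in t^lR .
\]
Apply this to $F=t^l$ with $l$ odd and to its translates under $N$. As
$l\to\infty$, the equivariance of $\bar\chi$ shows that $h$ is an invariant
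of $D(\al,0)$. By Lemma~\ref{L:inv}, $h$ is a constant $a$, and $a=0$ if
$\al\ne0$.

Put $\psi_1=\psi+aA$. By \eqref{E:A} its limit map is
$F\mapsto\chi(F)+a(F^\flat)'$, which is $O(t^{2l-c})$ on $\Theta_{2l}$. So
for almost all $n$ we have $T^{-1/2}\psi_1(g_F)=O(t^{2l-c})$ on a finite set
of representatives of $\Theta_{2l}/\Theta_{4l}$. The same estimate holds on
$\Theta_{4l}$, because $\psi_1$ has slope $\frac12$. By \eqref{E:add} it
holds on all of $\Theta_{2l}$. For $m=2^n+2l$ this means
$d_{\psi_1}(m)-m/2\ge l-c$.
\end{proof}

\begin{proposition}\label{P:improve}
Let $\al$ be even, and let $\psi:N\to D(\al,2)$ be degenerate. If
$\psi^\flat$ has slope $1$, then $\psi$ is a coboundary.
\end{proposition}
\begin{proof}
By Proposition~\ref{P:vanish} it suffices to show that $\psi$ has slope $1$.
Write $d=d_\psi$ and $\psi(F_g)=\psi(g)$. We have $d(2m)\ge m-C$. By
\eqref{E:layer} and \eqref{E:even}, $\psi$ therefore induces an equivariant
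homomorphism
\[
\Theta_m/\Theta_{2m}\to D(\al,2)/t^{m-C}R .
\]

Let $d_0(m)$ be the infimum of $\ord\psi$ on the squares in $\Theta_m$. By
Lemma~\ref{L:y}, every square in $\Theta_{m+2}$ is the image under $y-1$ of
a square in $\Theta_m$. So $d_0(m+2)\ge\min(d_0(m)+2,\,m-C)$, and induction
gives $d_0(m)\ge m-c$.

Now let $F\in\Theta_m$ be arbitrary. The order of $(y-1)*F^\flat$ is at
least $m/2+2$. Hence $(y-1)*F$ is the sum of a square in $\Theta_m$ and an
element of $\Theta_{m+4}$. Consequently
\[
\ord\bigl((y-1)*\psi(F)\bigr)\ge\min(d(m+4),\,m-c).
\]
Write $\psi(F)=u^2+tv^2$. Then $\ord v\ge m-c$ by hypothesis, and $y-1$
raises the order of $u^2$ by exactly $2$. So
$d(m)\ge\min(d(m+4),\,m-c)-2$ for a suitable $c$. Iterating, we get for all
$l$
\[
d(m)-\tfrac m2\ \ge\ \min\Bigl(d(m+4l)-\tfrac{m+4l}2,\ \tfrac m2-c-2\Bigr).
\]
The function $d$ is non-decreasing and $\psi$ is degenerate, so the first
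entry is unbounded in $l$. Hence $d(m)\ge m-c-2$.
\end{proof}

\section{Boundedness of the level in characteristic two}\label{S:two}

\begin{theorem}\label{T:bound}
The levels of the central extensions of $N$ by a group of order two are
bounded.
\end{theorem}

Assume that there is a sequence of extensions $E_\nu$ with levels
$w_\nu\to\infty$. We will change their sections until the conditions of
Definition~\ref{D:level} hold with $w_\nu-1$ in place of $w_\nu$. The index
$\nu$ is usually omitted.

\subsection{The limit of the crossed homomorphisms}
Choose integers $W=W_\nu$ divisible by $8$ such that $W-w$ is bounded, and
let $\omega\in\Z_2$ be their limit. If $\omega$ is an integer, we subtract it
from all $W_\nu$. So $\omega=0$ or $\omega\notin\Z$. Put $\al=-\omega/2$.

Let the sections $s_\nu$ be $c$-bounded with $c$ independent of $\nu$. Write
\[
\vp_\nu(g)(F)=\langle t^{-W}G_\nu(g)F\rangle\qquad(F\in\Theta_m).
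\]
The series $G_\nu(g)$ is determined modulo $t^{W-m-1}R$, and $W-m\to\infty$.
With this precision $G_\nu$ is a crossed homomorphism into $D(-W,4)$, and
$\ord G_\nu(g)\ge|g|-C$ with $C$ independent of $\nu$. Modulo a fixed power
$t^l$, it is a function from the finite group $N/N_{l+C}$ to a fixed finite
set. So the $G_\nu$ converge, uniformly on $N$, to a crossed homomorphism of
slope $1$,
\[
\vp:N\to D(-\omega,4).
\]

For $H\in K$ we may multiply each $s_\nu$ by the character
$F\mapsto\langle t^{-W}HF\rangle$. The sections remain $c$-bounded for a
larger $c$, and $\vp$ changes by $\delta H$. We call this a
\emph{modification} by $H$.

\begin{proposition}\label{P:sq}
After a modification we have $\vp=\psi^2$, where $\psi:N\to D(\al,2)$ is a
crossed homomorphism of slope $\frac12$.
\end{proposition}
\begin{proof}
The map $\vp^\flat$ takes values in $D(\al,3)$ and has slope $\frac12$. Its
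square takes values in $D(-\omega,6)$ and satisfies the hypotheses of
Proposition~\ref{P:vanish}. So it equals $\delta G$ for some $G$. The series
$G^\flat$ is an invariant of $D(\al,4)$, hence zero. Thus $G=H^2$ and
$\vp^\flat=\delta H$. The modification by $tH^2$ makes $\vp^\flat=0$.
\end{proof}

From now on $\vp=\psi^2$. By \eqref{E:flat}, for each $L$ and almost all
$\nu$ we have
\begin{equation}\label{E:edge}
\vp_\nu(g)(F)=\langle t^{-W/2}\psi(g)F^\flat\rangle
\qquad(g\in N,\ F\in\Theta_{w-L}).
\end{equation}
In particular these functions vanish on squares. Since $(FG)'$ is a square,
the form $b$ in Proposition~\ref{P:comp}(a) is invariant. Let $a\in k$ be
such that $\psi+aA$ is degenerate, as in Proposition~\ref{P:half}. If
$a\ne0$, then $\omega=0$.

\subsection{Induction on the level}
The next proposition is the counterpart of the level recursion of
\cite[Section 4]{SS}.

\begin{proposition}\label{P:rec}
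Let $B$ be an $\F_2$-valued function on the union of the sets
$\Theta_i\times\Theta_j$ with $i,j\ge m_0$ and $i+j\ge n_0$. Assume that $B$
is bi-additive on each of them, is invariant under $x$ and $y$, and vanishes
if $i+j$ is large. Assume also that $B(\xi e_i,\zeta e_j)=0$ for all
$\xi,\zeta\in k$ whenever $\min(i,j)<m_0+4$. Then $B$ vanishes on
$\Theta_i\times\Theta_j$ for $i,j\ge m_0$ and $i+j\ge n_0+6$.
\end{proposition}
\begin{proof}
The scalars $\xi,\zeta$ stay fixed in each equation below, and we omit them.
We call $i+j$ the level of $B(e_i,e_j)$. The sign $\equiv$ means equality up
to values of higher level.

First consider the values with $j$ odd. Since $y*e_i=(1+t^2)^ie_i$,
invariance under $y$ gives
\[
i\,B(e_{i+2},e_j)+B(e_i,e_{j+2})\equiv0\qquad(j\text{ odd}),
\]
and the omitted values also have an odd second index. Suppose that some
$B(e_i,e_j)$ with $j$ odd and level $\ge n_0+2$ is non-zero. Choose the level
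maximal, and then $i$ minimal. By hypothesis $i,j\ge m_0+4$. If $i$ is even,
the equation for $(i,j-2)$ gives $B(e_i,e_j)=0$. If $i$ is odd, the equation
for $(i-2,j)$ gives $B(e_i,e_j)=B(e_{i-2},e_{j+2})=0$. Both are
contradictions. The same argument applies with the two arguments exchanged.

So from level $n_0+2$ on, $B(F,G)$ depends only on $F^\flat$ and $G^\flat$.
Note that $e_{2u}^\flat=t^u$, and put $B_{u,v}=B(e_{2u},e_{2v})$. The actions
of $x$ and $y$ on $D(0,0)$ give
\[
uB_{u+1,v}+vB_{u,v+1}\equiv0,\qquad uB_{u+2,v}+vB_{u,v+2}\equiv0 .
\]
Suppose that $B_{u,v}\ne0$ with level $\ge n_0+6$ maximal, and then $u$
minimal. If $u$ is even, the first equation for $(u-1,v)$ is a
contradiction. If $u$ is odd, the second equation for $(u-2,v)$ is one.
\end{proof}

\begin{proposition}\label{P:b}
For each $L$ there is $m_0$ such that for almost all $\nu$
\[
b(F,G)=\langle a\,t^{-W/2}(F^\flat)'G^\flat\rangle
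\]
whenever $F\in\Theta_i$, $G\in\Theta_j$, $i,j\ge m_0$ and $i+j\ge w-L$.
\end{proposition}
\begin{proof}
Put $n_0=w-L-6$, and let $b_0$ be the right side. It is symmetric, because
$t^{-W/2}$ is a square. If $a\ne0$, then $W\to0$ in $\Z_2$, so
$\ga(t^{-W/2})/t^{-W/2}\to1$ uniformly in $\ga$. Hence for almost all $\nu$
the form $b_0$ is invariant at all levels $\ge n_0$.

Let $\psi_1=\psi+aA$. As it is degenerate, we can choose $m_0$ such that
$m_0$ and $d_{\psi_1}(m_0)-m_0/2$ are both as large as we wish. Let
$g\in N_{m_0}$ and $G\in\Theta_j$ with $j\ge n_0-m_0-4$. By \eqref{E:edge}
and \eqref{E:A}, for almost all $\nu$ the difference of $b(F_g,G)$ and the
expression $b_0(F_g,G)$ is
\[
\bigl\langle t^{-W/2}\bigl(\psi_1(g)+O(t^{m_0-1})\bigr)G^\flat\bigr\rangle .
\]
Here $t^{-W/2}G^\flat$ has order at least $-m_0/2-c$, where $c$ does not
depend on $m_0$ or $\nu$. So the residue vanishes for our choice of $m_0$.
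By symmetry, $B=b-b_0$ satisfies the hypotheses of Proposition~\ref{P:rec}.
\end{proof}

\subsection{The squaring function}
Fix $L$ and let $2i\ge w-L$. By Propositions~\ref{P:comp}(b) and~\ref{P:b},
for almost all $\nu$ the function $P$ is additive and invariant on the
squares in $\Theta_i$. By Lemma~\ref{L:y} it vanishes on the squares in
$\Theta_{i+2}$. On $\Theta_{i+2}$ the value $P(F)$ therefore depends only on
$F^\flat$. For $f\in K$ we define
\[
Q(f)=\lim_\nu P(F),\qquad\text{where } F=t^{W/2+1}f^2,\quad F^\flat=t^{W/4}f .
\]
Then $Q$ vanishes on $t^CR$ for some $C\ge0$. We let $N$ act on $f$ as in
$D(-\al/2,0)$. Note that $W/4$ is even and that $(FF')^\flat=(F^\flat)^2$.
From Propositions~\ref{P:comp}(b) and~\ref{P:b}, together with \eqref{E:edge}
and \eqref{E:flat}, we obtain
\begin{align}
Q(f+v)&=Q(f)+Q(v)+\langle a\,v'f\rangle,\label{E:Q1}\\
Q(\ga^{-1}*f)&=Q(f)+\langle\psi(\ga)f^2\rangle
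 =Q(f)+\langle\psi(\ga)^\flat f\rangle.\label{E:Q2}
\end{align}

\begin{proposition}\label{P:aA}
After a further modification we have $\psi=aA$.
\end{proposition}
\begin{proof}
Let $\ga\in N_n$ and $\ord f>C-n$. Then $v=\ga^{-1}*f-f$ lies in $t^CR$. By
\eqref{E:Q1} and \eqref{E:Q2},
\[
\langle\psi(\ga)^\flat f\rangle=\langle a\,v'f\rangle=\langle a\,vf'\rangle .
\]
If $a\ne0$, then $\al=0$, and $v=Ff'+O(t^{2n}f)$ with $F=F_{\ga^{-1}}$. Using
\eqref{E:flat} and \eqref{E:A} we find
\[
\langle a\,vf'\rangle=\langle aF(f')^2\rangle
=\langle\sqrt a\,F^\flat f'\rangle=\langle\sqrt a\,(F^\flat)'f\rangle
=\langle\sqrt a\,A(\ga)f\rangle .
\]
The error terms have no residue, since $\ord f>-n$ and
$A(\ga^{-1})=A(\ga)+O(t^n)$. Now $(aA)^\flat=\sqrt a\,A$. So in either case
$(\psi+aA)(\ga)^\flat$ pairs to zero with all $f$ of order $>C-n$. This says
that $(\psi+aA)^\flat$ has slope $1$. By Proposition~\ref{P:improve} we have
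$\psi+aA=\delta H$, and we modify by $H^2$.
\end{proof}

For the new sections $\psi+aA=0$ is degenerate. So everything above applies
to them with the same constant $a$, and we now use their functions $b$, $P$
and $Q$.

\begin{proposition}\label{P:a0}
We have $a=0$.
\end{proposition}
\begin{proof}
Assume $a\ne0$, so that $\al=0$. Let $n$ be even and large, and let
$\ga^{-1}(t)=t+t^n$. Then $j(\ga)=1$ and $A(\ga)=0$, so $Q$ is invariant
under $\ga^{-1}$. For $f=\xi t^{1-n}$ with $\xi\in k$ we have
\[
v=\ga^{-1}(f)-f=\xi+\xi\tbinom{1-n}{2}t^{n-1}+O(t^{2n-2}).
\]
By \eqref{E:Q1} we have $Q(v)=Q(\xi)$, and then
\[
0=Q(f+v)-Q(f)=Q(\xi)+\tbinom{1-n}{2}\Tr_{k/\F_2}(a\xi^2).
\]
The binomial coefficient is congruent to $n/2$ modulo $2$. Comparing
$n\equiv0$ and $n\equiv2\bmod4$ gives $\Tr_{k/\F_2}(a\xi^2)=0$ for all $\xi$.
This contradicts $a\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bound}]
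We now have $a=0$ and $\psi=0$. By Proposition~\ref{P:b} there is $m_0$ such
that for almost all $\nu$ we have $b(g,h)=0$ if $|g|+|h|\ge w$ and both
depths are at least $m_0$. If $|g|<m_0$ and $|g|+|h|\ge w$, then
$b(g,h)=\vp_\nu(g)(h)=0$ by \eqref{E:edge}. The case $|h|<m_0$ is symmetric.

By \eqref{E:Q1} and \eqref{E:Q2}, $Q$ is an invariant continuous additive
function on $D(-\al/2,0)$. It is given by an invariant of $D(\al/2,2)$, so it
vanishes by Lemma~\ref{L:inv}. Only finitely many classes of $f$ modulo
$t^CR$ occur for elements of depth $\ge w/2$. Hence for almost all $\nu$ we
have $P(g)=0$ whenever $2|g|\ge w$.

Thus $E_\nu$ has level at most $w_\nu-1$, which is a contradiction.
\end{proof}

\section{The number of relations for $p\ge11$}\label{S:odd}

\subsection{Leading terms}
In this section $k=\F_p$ with $p\ge11$. Write $g(t)=t+\sum a_mt^{m+1}$. A
normalized continuous cochain on $N_j$ is, in a unique way, a polynomial in
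the coordinates of its arguments with degree less than $p$ in each of them.
We give $a_m$ the weight $m$. The \emph{level} of a cochain is the highest
weight which occurs in it.

The group law is homogeneous. To compute the differential $\delta$ one
substitutes it and then replaces $a_m^p$ by $a_m$. This replacement lowers
the weight by $m(p-1)$. If we replace $a_m^p$ by $0$ instead, we get a
homogeneous differential $\delta_0$, that of the Frobenius kernel. Its
cohomology is the restricted cohomology $\Hr^*(\n_j)$ of
\[
\n_j=\bigoplus_{m\ge j}\F_pe_m,\qquad [e_m,e_l]=(l-m)e_{m+l},\qquad
e_m^{[p]}=\begin{cases}e_{pm},&p\mid m,\\0,&p\nmid m,\end{cases}
\]
see \cite[I.9]{Ja}. So the part $c_w$ of weight $w$ of a cocycle $c$ of level
at most $w$ has a class $[c_w]\in\Hr^2(\n_1)_w$. If this class vanishes, $c$
is cohomologous to a cocycle of lower level.

By \cite{Ho}, $\Hr^2(\n_j)$ classifies the central extensions of restricted
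Lie algebras by a line spanned by $z$ with $z^{[p]}=0$. There is an exact
sequence
\begin{equation}\label{E:hoch}
H^1(\n_j)\to(\n_j^*)^{(1)}\to\Hr^2(\n_j)\to H^2(\n_j).
\end{equation}
The Frobenius twist $(\n_j^*)^{(1)}$ has one basis element in each weight
$pn$ with $n\ge j$. Its image $\beta_n$ is the split Lie algebra extension in
which $z$ is added to $e_n^{[p]}$. For $j\le3$ we have $\beta_n\ne0$, since
$e_{pn}$ is a commutator in $\n_j$.

By Lemma~\ref{L:app}(a) and \eqref{E:hoch}, the space $\Hr^2(\n_1)_w$
vanishes unless $w=5$, $w=7$ or $p\mid w$. It has dimension at most one for
$w=5,7$. For $w=pn$ each class is given by two constants $\mu$ and $\lambda$:
\begin{equation}\label{E:ext}
\begin{aligned}
{}[\hat e_m,\hat e_l]&=(l-m)\hat e_{m+l}+\mu(m^3-m)\delta_{m+l,w}\,z,\\
\hat e_m^{[p]}&=\widehat{e_m^{[p]}}+\lambda\,\delta_{m,n}\,z .
\end{aligned}
\end{equation}

\subsection{Invariance under two vector fields}
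For $i=1,2$ consider the flow of $e_i$,
\[
\ga_b:t\mapsto t(1-ibt^i)^{-1/i}.
\]
Its coefficients are polynomials in $b$. It acts on $\Hr^2(\n_{i+1})$ by
$\sum_r b^r\Delta_r$, where $\Delta_r$ lowers weights by $ri$.

\begin{proposition}\label{P:flow}
Let $c$ be a cocycle on $N$ of level at most $w=pn$. Let $i=1$ and $n\ge2$,
or $i=2$ and $n\ge p$. Then $\Delta_p[c_w]=0$ in $\Hr^2(\n_{i+1})$.
\end{proposition}
\begin{proof}
Restrict $c$ to $N_{i+1}$. There the replacement of $a_m^p$ by $a_m$ lowers
weights by at least $(i+1)(p-1)>ip$. So in weights $\ge w-ip$ the
differential and the action of $N$ by conjugation are those of the Frobenius
kernel. In particular the components $c_l$ with $l\ge w-ip$ define classes in
$\Hr^2(\n_{i+1})$.

Conjugation by $\ga\in N$ changes $c$ by the coboundary of
$h\mapsto\pm\bigl(c(\ga,\ga^{-1}h\ga)-c(h,\ga)\bigr)$, a cochain of level at
most $w$. Taking the component of weight $w-ip$ we find
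\[
\sum_{r=1}^pb^r\Delta_r[c_{w-ip+ri}]=0\qquad\text{for all } b\in\F_p .
\]
The functions $b,\dots,b^{p-1}$ on $\F_p$ are linearly independent, and
$b^p=b$. Hence $\Delta_p[c_w]=-\Delta_1[c_{w-i(p-1)}]$. The right side
vanishes by Lemma~\ref{L:app}(b),(c) and \eqref{E:hoch}.
\end{proof}

\begin{proposition}\label{P:upper}
In \eqref{E:ext}, the leading term of a cocycle on $N$ has $\mu=0$ if
$n\ge2$, and also $\lambda=0$ if $n\ge3$. Consequently
$\dim H^2(N,\F_p)\le5$.
\end{proposition}
\begin{proof}
Suppose first that $p\nmid n$ and $n\ge2$. The Lie algebra cocycle in
\eqref{E:ext} is $\mu v_n$, where $v_n(F,G)=\res(t^{-pn}F'''G\,dt)$. For
$i=1$ the $\ga_b$ are M\"obius transformations, so they commute with the map
$F\mapsto F'''(dt)^2$. Moreover $\ga_b(t^{-pn})=t^{-pn}(1-b^pt^p)^n$. Hence
$\Delta_pv_n=\pm nv_{n-1}$. The cocycle $v_{n-1}$ is not a coboundary on
$\n_2$. Indeed, its values $m^3-m$ for $m=2,3$ are $6$ and $24$, while those
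of a coboundary are proportional to $2$ and $3$. So
Proposition~\ref{P:flow} gives $\mu=0$.

Now the class is $\lambda\beta_n$. From
$\ga_b*e_{n-i}=e_{n-i}+(n-2i)be_n+\cdots$ we get
$\Delta_p\beta_n=(n-2i)\beta_{n-i}$. For $n\ge3$ we take $i=1$ if
$n\not\equiv2$, and $i=2$ if $n\equiv2\bmod p$. This gives $\lambda=0$.

Suppose next that $p\mid n$, and let $i\in\{1,2\}$. If $X^{[p]}=0$, then
$\hat X^{[p]}$ is a multiple of $z$. This multiple depends only on $X$ and,
linearly, on the class of the extension. We extend the scalars to $\F_p[b]$
and ignore the $e_m$ with $m>w$. By Proposition~\ref{P:flow}, for
$X=\ga_b*e_{n-i}$ the coefficient of $b^p$ in $\hat X^{[p]}$ vanishes.

We have $e_{n-i}=t^ne_{-i}$ and $\ga_b*e_{-i}=e_{-i}-2ibe_0+i^2b^2e_i$. As
$t^n$ is a $p$-th power, it follows that modulo $b^{p+1}$
\[
X\equiv Y+\mathrm{const}\cdot b^pe_{n-i+ip},\qquad
Y=e_{n-i}-2ibe_n+i^2b^2e_{n+i},
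\]
and that $Y^{[p]}=0$. The extra term does not affect the coefficient of
$b^p$, because $\hat e_{n-i}$ and $\hat e_{n-i+ip}$ commute.

For $p\mid m$ put $h_m=\hat e_m+\frac12\mu(1-i^2)\delta_{m,w}z$. By
\eqref{E:ext}, the $h_m$ and the $\hat e_m$ with $m\equiv\pm i\bmod p$ span a
Lie subalgebra $\mathfrak s$ which does not contain $z$. By Jacobson's
formula, $\hat Y^{[p]}$ is the sum of $(-2ib)^p(\hat e_w+\lambda z)$ and an
element of $\mathfrak s$. Since $Y^{[p]}=0$, that element is $-(-2ib)^ph_w$.
Therefore
\[
\hat Y^{[p]}=(-2ib)^p\Bigl(\lambda-\tfrac12\mu(1-i^2)\Bigr)z .
\]
The equations for $i=1$ and $i=2$ give $\lambda=\mu=0$.

The possible leading terms thus span at most one dimension in each of the
weights $5$, $7$ and $2p$, at most two in weight $p$, and none elsewhere.
Descending induction on the level gives the bound.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{P:lower}
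We have $\dim H^1(N,\F_p)=2$ and $\dim H^2(N,\F_p)\ge5$.
\end{proposition}
\begin{proof}
The algebra $\n_1$ is generated by $e_1$ and $e_2$, so $\Hr^1(\n_1)$ has
dimension one in the weights $1$ and $2$ and vanishes otherwise. The
characters $a_1$ and $a_2-a_1^2$ of $N$ have these leading terms. This gives
the first claim.

A central extension of $\n_1$ of weight $w\le p$ is restrictable by
Jacobson's criterion. Indeed, the values of $(\ad\hat e_m)^p$ and of
$\ad\widehat{e_m^{[p]}}$ have weight greater than $p$, so they do not involve
$z$. By Lemma~\ref{L:app}(a) and \eqref{E:hoch}, $\Hr^2(\n_1)$ has dimensions
$1,1,2$ in the weights $5,7,p$.

Let $c$ be a $\delta_0$-cocycle of one of these weights. Then $\delta c$ has
level at most $1$, so $\delta c=0$. The four classes of $N$ obtained in this
way are independent. For if a combination of level $w\ge5$ equals $\delta u$,
then $u$ has level at most $w$, since $\Hr^1(\n_1)$ vanishes in higher
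weights. The leading term of the combination is then a
$\delta_0$-coboundary.

Finally, restrict to the subgroup $\{\ga_b\mid b\in\F_p\}$ for $i=2$. On it a
cocycle $c$ of level at most $p$ is a polynomial of degree at most $p/2$, so
$\sum_bc(\ga_b,\ga_1)=0$. The character $a_2-a_1^2$ is non-trivial on this
subgroup of order $p$. For its Bockstein the same sum is therefore non-zero.
This is a fifth independent class.
\end{proof}

\appendix
\section{Calculations for the Lie algebras $\n_j$}\label{S:app}

The weights $5$ and $7$ below are those found by Goncharova \cite{Gon} in
characteristic zero. Part (a) is known, cf.\ \cite{Car}, \cite{Er}, and is
included for completeness.

\begin{lemma}\label{L:app}
Let $p\ge11$.

\noindent
(a) The space $H^2(\n_1)_w$ has dimension one for $w=5$, $w=7$ and $p\mid w$,
and vanishes otherwise. For $p\mid w$ it is spanned by the cocycle
$(m^3-m)\delta_{m+l,w}$.

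\noindent
(b) If $w\equiv1\bmod p$ and $w\ge10$, then $H^2(\n_2)_w=0$.

\noindent
(c) If $w\equiv2\bmod p$ and $w\ge3p+7$, then $H^2(\n_3)_w=0$.
\end{lemma}
\begin{proof}
A $2$-cochain of weight $w$ on $\n_j$ is given by the numbers
$c_m=c(e_m,e_{w-m})$ for $j\le m\le w-j$, subject to $c_{w-m}=-c_m$. The
coboundaries are the multiples of $c_m=w-2m$. The cocycle conditions are
\[
(m,l):\qquad (l-m)c_{m+l}=(w-m-2l)c_m+(2m+l-w)c_l
\]
for $m,l\ge j$ with $m+l\le w-j$.

\medskip\noindent
(a) By $(1,l)$ and $(2,l)$, a cocycle is determined by $c_1$ and $c_2$. So
$\dim H^2(\n_1)_w\le1$. If $p\mid w$, then $c_m=m^3-m$ is a cocycle and not a
coboundary. For $w\le7$ the only conditions not implied by antisymmetry are
$(1,2)$ for $w=6$ and $w=7$. Counting gives the claim in these weights. Now
let $w\ge8$ and $p\nmid w$.

If $w\not\equiv2$, we subtract a coboundary so that $c_1=0$, and put $u=c_2$.
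Then
\[
c_3=(4-w)u,\qquad 2c_4=(5-w)c_3,\qquad 3c_5=(6-w)c_4 ,
\]
while $(2,3)$ gives $c_5=(w-8)u+(7-w)c_3$. Hence $w(w-2)(w-7)u=0$. If
$w\equiv7$, we find $c_5=-u$, and $c_6=c_7=0$ from $(1,5)$ and $(1,6)$. But
$(2,5)$ gives $3c_7=-7u$. So $u=0$ in all cases.

If $w\equiv2$, we arrange $c_2=0$ and put $u=c_1$. Then $c_3=-3u$, $c_4=-7u$
and $3c_5=-35u$, while $(2,3)$ gives $c_5=-15u$. So $u=0$.

\medskip\noindent
(b) By $(2,l)$ and $(3,l)$, a cocycle is determined by $c_2,c_3,c_4$. We
arrange $c_2=0$ and put $u=c_3$, $v=c_4$. Then $c_5=6u$ and $2c_6=7v$. The
conditions $(2,5)$ and $(3,4)$ give $c_7=16u=-10u+9v$. The conditions $(2,6)$
and $(3,5)$ give $4c_8=9c_6=96u$. Thus $26u=9v$ and $64u=21v$, which implies
$u=v=0$.

\medskip\noindent
(c) By $(3,l)$ and $(4,l)$, a cocycle is determined by $c_3,\dots,c_6$. We
arrange $c_p=0$. Let $3\le m\le p+2$ with $m\ne p$ and $3m\not\equiv2$. The
condition $(m,m+p)$ gives $c_{m+p}=c_m$. Then $(m,p)$ gives $wc_m=0$. This
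shows $c_3=\dots=c_6=0$, except that $c_5$ is not covered if $p=13$. In that
case $c_4=c_9=0$, and $(4,5)$ gives $11c_5=0$.
\end{proof}

\end{document}
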